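\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\diam}{\mathrm{diam}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Lipschitz-free cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lipschitz-free space over a doubling metric space need not have finite cotype. More precisely, if $M$ is a Carnot group or a finitely generated nilpotent group whose commutator subgroup has dimension at least two, then all finite dimensional normed spaces are uniformly complemented in $\F(M)$. Consequently the $1$-Wasserstein space over $M$ contains every finite metric space almost isometrically, and $\Lip_0(M)$ is isomorphic to $\Lip_0(c_0)$ and fails the approximation property. In the opposite direction, we show that the Lipschitz-free space over a random regular graph has cotype $2$, with a constant depending only on the degree. Thus a sequence of expanders embeds isometrically into a Banach space of cotype $2$.
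\end{abstract}

\maketitle

\section{Introduction}

In 1986 Bourgain~\cite{Bou86} proved that the Lipschitz-free space over $\ell_1$ does not have finite cotype. Recall that the \emph{Lipschitz-free space} $\F(M)$ over a metric space $(M,d)$ is the completion of the space of finitely supported signed measures of total mass zero under the norm
$$
\|\mu\|=\sup\Bigl\{\int f\,d\mu:\ f:M\to\R \text{ is $1$-Lipschitz}\Bigr\}.
$$
Its dual is the space $\Lip_0(M)$ of Lipschitz functions vanishing at a base point. A Banach space $X$ has \emph{cotype} $q$ with constant $C$ if all finite sequences in $X$ satisfy
$$
\Bigl(\sum_i\|x_i\|^q\Bigr)^{1/q}\le C\,\E_\e\Bigl\|\sum_i\e_ix_i\Bigr\|,
$$
where the $\e_i$ are independent uniform signs.

Bourgain's examples have unbounded dimension, and he asked what happens when the dimension is fixed. Equivalently, can the $1$-Wasserstein space over a finite dimensional space contain all finite metric spaces? Andoni, Naor and Neiman~\cite{ANN} recalled this question for $\R^k$. They proved that for $p>1$ the $p$-Wasserstein space over $\R^3$ contains the $1/p$-snowflake of every finite metric space, but their method does not reach $p=1$. The results of~\cite{NS,BGS,GORY} show that the free spaces over various finite dimensional spaces do not embed into $L_1$, which is much weaker than failing cotype.

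The usual metric notion of finite dimensionality is the \emph{doubling} condition: every ball is covered by boundedly many balls of half its radius. We know of no earlier doubling space whose free space fails to have finite cotype. Here we settle the problem for doubling spaces, by showing that most nilpotent groups have the following stronger property.

\begin{definition}
A metric space $M$ has \emph{property} (U) if there is $C<\infty$ such that for every finite dimensional normed space $E$ there are linear operators $T:E\to\F(M)$ and $S:\F(M)\to E$ with $ST=I_E$ and $\|S\|\|T\|\le C$.
\end{definition}

Taking $E=\ell_\infty^N$ shows that $\F(M)$ then has no finite cotype.

\begin{theorem}\label{thm:main}
Let $M$ be either a Carnot group whose commutator subgroup has dimension at least $2$, or a finitely generated nilpotent group, with a word metric, whose commutator subgroup has Hirsch length at least $2$. Then $M$ has property {\rm(U)}.
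\end{theorem}

All of these spaces are doubling. They include the Engel group, the square of the Heisenberg group, and the group of $4\times4$ upper unitriangular integer matrices. The only Carnot groups left out are Euclidean spaces and products of a Heisenberg group with a Euclidean space. In particular, we do not answer Bourgain's question for $\R^k$ itself.

The proof starts from the smoothing argument by which Mendel and Naor showed that cotype implies metric cotype~\cite[Lemma~5.4]{MN08}. After averaging over a large box, a signed sum of coordinate differences equals one diagonal difference, up to boundary terms. Read in the free space, this says that the smoothed coordinate differences on the $\ell_\infty^N$ grid span a copy of $\ell_\infty^N$. The obstacle in a doubling space is that a point cannot be adjacent to $2^N$ separated points at once. We therefore replace points by long wires, and braid the wires so that each meets its neighbors one at a time. Moving mass along the wires is far more expensive than moving it across the meetings. However, when the braid is repeated at $m$ scales, the costs at the meetings add up, while the flows along the wires are orthogonal and largely cancel. A second use of box averaging lifts the construction from two model groups to the general case.

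Wires appear already in~\cite{ANN}, where they are cheap because $p>1$. We also use the fact that a horizontal curve can oscillate in central directions at a cost in length of fourth order. This fact underlies Li's work on Markov convexity~\cite{Li}.

Our second result goes in the opposite direction. Pisier~\cite{Pis} and Mendel and Naor~\cite{MN14} asked whether expanders satisfy a Poincar\'e inequality with values in every Banach space of finite cotype. This holds under additional hypotheses, such as an unconditional basis; see~\cite{Oza,Pol}. It fails in general, by the recent construction of a coarsely universal space of finite cotype~\cite{Univ}. Universality cannot hold for bi-Lipschitz embeddings, since metric cotype forbids it. So the question remained whether a Banach space that contains a sequence of expanders with \emph{bounded distortion} can have finite cotype. It can.

\begin{theorem}\label{thm:exp}
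For every $\Delta\ge3$ there is $C_\Delta<\infty$ with the following property. If $G$ is a uniformly random $\Delta$-regular graph on $n$ vertices, then with probability tending to $1$ as $n\to\infty$, the space $\F(G)$ has cotype $2$ with constant $C_\Delta$.
\end{theorem}

The proof uses the sparsity of small subsets of random graphs, which was applied to embeddings in~\cite{ALNRRV,MN15}. The latter paper, like Kondo's~\cite{Kon}, places expanders in CAT(0) cones. Proving cotype by constructing bounded functionals with prescribed Rademacher coefficients follows Bourgain's work on $L_1/H^1$~\cite{Bou84}.

\subsection{Some applications}

\subsubsection*{1) Universal Wasserstein spaces.}
Let $\mathcal P_1(M)$ be the space of Borel probability measures on $M$ with finite first moment, equipped with the $1$-Wasserstein distance.

\begin{theorem}\label{thm:W}
Let $M$ be as in Theorem~{\rm\ref{thm:main}}, or a closed ball in one of those Carnot groups. Then for every $\eta>0$, every finite metric space embeds into $\mathcal P_1(M)$ with distortion $1+\eta$.
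\end{theorem}

\subsubsection*{2) Spaces of Lipschitz functions.}
The free space over a doubling space has the bounded approximation property~\cite{LP}. Its dual can behave very differently. The next theorem also contributes to the isomorphic classification of Lipschitz spaces over Carnot groups, which was studied in~\cite{CCD}.

\begin{theorem}\label{thm:Lip}
Let $M$ be as in Theorem~{\rm\ref{thm:main}}. Then $\Lip_0(M)$ is isomorphic to $\Lip_0(c_0)$. It contains a complemented copy of the dual of every separable Banach space, and it fails the approximation property.
\end{theorem}

\subsubsection*{3) Euclidean distortion.}
Let $c_2^n(X)$ be the largest Euclidean distortion of an $n$-point subset of $X$. Bourgain~\cite{Bou85} proved that $c_2^n(X)=O(\log n)$. This is sharp when $X$ has no finite cotype, whereas $c_2^n(\ell_1)\asymp\sqrt{\log n}$; see~\cite{CNR}. Finite cotype alone gives no improvement.

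\begin{theorem}\label{thm:dist}
There is a Banach space $X$ of cotype $2$ that contains isometric copies of a sequence of $3$-regular expanders and satisfies $c_2^n(X)\asymp\log n$.
\end{theorem}

\section{Preliminaries and notation}

We write $|\cdot|$ for Euclidean norms and $\langle f,\mu\rangle=\int f\,d\mu$. We use the following standard facts (see~\cite{GK}).
\begin{itemize}
\item The map $x\mapsto\delta_x-\delta_{x_0}$ embeds $M$ isometrically into $\F(M)$.
\item If $A\subseteq M$ then $\F(A)$ is isometrically a subspace of $\F(M)$.
\item A Lipschitz map $\Phi$ from $M$ to a Banach space induces an operator $\mu\mapsto\int\Phi\,d\mu$ on $\F(M)$, of norm $\Lip(\Phi)$. Every bounded operator on $\F(M)$ arises in this way, so its norm can be computed on the vectors $\delta_x-\delta_y$.
\end{itemize}

\begin{theorem}[Lee and Naor {\cite[Theorem 1.6]{LN}}]\label{thm:LN}
Let $A$ be a doubling subset of a metric space $M$. Every Lipschitz map from $A$ to a Banach space extends to $M$, with its Lipschitz constant multiplied by a factor that depends only on the doubling constant of $A$.
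\end{theorem}

In property (U) we may assume that $T$ takes values in $\F(A)$ for a finite set $A$. Indeed, approximate $T$ by such an operator $T'$ and replace $S$ by $(ST')^{-1}S$.

\begin{lemma}\label{lem:local}
Let $M_0$ be a doubling space with property {\rm(U)}. If the finite subsets of $M_0$ embed into $M$ with uniformly bounded distortion, then $M$ has property {\rm(U)}.
\end{lemma}

\begin{proof}
Take $A\subseteq M_0$ as above. Transport $T$, and the Lipschitz map $A\to E$ that defines $S$, to a copy of $A$ in $M$. These copies are uniformly doubling, so Theorem~\ref{thm:LN} extends the transported map to $M$.
\end{proof}

A \emph{Carnot group} is a simply connected Lie group whose Lie algebra has a grading $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$ generated by $\mathfrak g_1$. It carries the left-invariant Carnot--Carath\'eodory metric defined by a norm on $\mathfrak g_1$. Any two continuous left-invariant metrics that are homogeneous under the dilations are bi-Lipschitz equivalent. So the choice of norm is immaterial, and the Carnot subgroup generated by a subspace of $\mathfrak g_1$ is bi-Lipschitz embedded.

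\section{Warmup: the case of grids}

We first reduce property (U) to a statement about finite metric spaces. The next lemma is the smoothing argument of~\cite{MN08} for a general norm. It is also a finite version of the lifting theorem of Godefroy and Kalton~\cite{GK}.

\begin{lemma}\label{lem:grid}
Let $E=(\R^N,\|\cdot\|)$ be a normed space. There are a finite set $V\subseteq E$ and operators $U:E\to\F(V)$ and $\beta:\F(V)\to E$ with $\beta U=I_E$, $\|\beta\|\le1$ and $\|U\|\le2$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the uniform probability measure on $\{0,\dots,R-1\}^N$, and let $\tau_v$ denote translation by $v$. Put
$$
V=\{0,\dots,R\}^N,\qquad D(v)=\tau_v\lambda-\lambda,\qquad Uv=\sum_jv_jD(e_j).
$$
The barycenter map $\beta\mu=\int x\,d\mu(x)$ satisfies $\|\beta\|\le1$ and $\beta U=I_E$.

Clearly $\|D(v)\|\le\|v\|$. For $w\in\Z^N$ the measure $D(w)$ has total variation at most $2\|w\|_1/R$. Hence
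$$
\|D(v+w)-D(v)-D(w)\|=\|\tau_vD(w)-D(w)\|\le\frac{2\|v\|\|w\|_1}{R}.
$$
By induction, $\|Uv-D(v)\|\to0$ as $R\to\infty$ for each fixed $v\in\Z^N$. Thus $\limsup_R\|Uv\|\le\|v\|$ for every rational vector $v$. The unit ball of $E$ lies in the convex hull of finitely many rational vectors of norm less than $2$. Therefore $\|U\|\le2$ for large $R$.
\end{proof}

\section{Two jet groups}\label{sec:jet}

In this section $(k,l)$ is either $(1,2)$ or $(2,1)$. Let $J$ be the space of $k$-jets of maps $\R\to\R^l$, with coordinates $(t,p_0,\dots,p_k)\in\R\times(\R^l)^{k+1}$. A curve is \emph{horizontal} if $\dot p_r=p_{r+1}\dot t$ for all $r<k$, and its length is $\int(\dot t^2+|\dot p_k|^2)^{1/2}$. With the resulting path metric $d$, the space $J$ is a Carnot group~\cite{War}. In a suitable basis, the nonzero brackets of its Lie algebra are
\begin{align}
[X,Y_1]&=Z_1,& [X,Y_2]&=Z_2 &&\text{if }(k,l)=(1,2),\label{eq:alg1}\\
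[X,Y]&=Z,& [X,Z]&=W &&\text{if }(k,l)=(2,1).\label{eq:alg2}
\end{align}
Throughout this section, the constants implicit in $\lesssim$ and $\asymp$ are universal.

For a smooth map $u:\R\to\R^l$ write $\mathsf ju(t)=(t,u(t),\dots,u^{(k)}(t))$. This is a horizontal curve of speed $(1+|u^{(k+1)}|^2)^{1/2}$. The definition of length gives
\begin{equation}\label{eq:proj}
d(\mathsf ju(t),\mathsf jv(t'))\ge\max\bigl\{|t-t'|,\ |u^{(k)}(t)-v^{(k)}(t')|\bigr\}.
\end{equation}
Translating $t$ and adding the jet of a polynomial of degree at most $k$ are isometries. The map $(t,p_r)\mapsto(st,s^{k+1-r}p_r)$ multiplies distances by $s$. It follows that
\begin{equation}\label{eq:box}
d(\mathsf ju(t),\mathsf jv(t))\asymp\sum_{r=0}^k|u^{(r)}(t)-v^{(r)}(t)|^{1/(k+1-r)}.
\end{equation}

\begin{prop}\label{prop:jet}
For every finite metric space $(V,\rho)$ there are operators $T:\F(V)\to\F(J)$ and $S:\F(J)\to\F(V)$ with $ST=I$, $\|S\|\lesssim1$ and $\|T\|\lesssim1$.
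\end{prop}

Together with Lemma~\ref{lem:grid}, this shows that $J$ has property (U). To prove it, write $n=|V|\ge2$ and $D=\diam(V)$, and rescale so that the smallest positive distance in $V$ is $1$.

\subsection{The braid}

\begin{lemma}\label{lem:braid}
There are $c\in(0,1)$ and smooth $1$-periodic maps $\psi_a:\R\to\R^l$, $a\in V$, with $\sum_a\psi_a=0$, such that for all $a\ne b$ the difference $\phi=\psi_a-\psi_b$ has the following properties.
\begin{enumerate}
\item[(i)] For every $s$, either $|\phi^{(k-1)}(s)|\ge\frac12\rho(a,b)^2$, or $k=2$ and $|\phi(s)|\ge c$.
\item[(ii)] There is $s_{ab}\in[0,1]$ with $|\phi^{(k-1)}(s_{ab})|=\rho(a,b)^2$. If $k=2$ then also $\phi(s_{ab})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Think of $\psi_a(s)$ as the position of a particle at time $s$. The particles are parked at distinct places, and they make smooth round trips one at a time.

If $(k,l)=(1,2)$, park them on a horizontal line in the plane, with spacing $D^2$. For each pair $\{a,b\}$ in turn, particle $a$ rises to height $D^2$ and moves horizontally until it is above $b$. It then descends to height $\rho(a,b)^2$ and retraces its path. Properties (i) and (ii) are immediate.

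If $(k,l)=(2,1)$, each particle $a$ in turn travels beyond all the parking places in both directions and returns. Whenever it passes the place of another particle $b$, its speed is exactly $\rho(a,b)^2$. Only finitely many instantaneous speeds are prescribed, so the trip fits in any time slot. Thus $\phi$ has zeros, and $|\phi'|=\rho(a,b)^2$ at each of them. This gives (ii), and (i) follows by compactness.

Finally, subtract $\frac1n\sum_b\psi_b$ from every $\psi_a$.
\end{proof}

Let $B\ge1$ bound all derivatives of order at most $k+2$ of all the $\psi_a$. Fix an integer $K\ge1+\max\{D,8B/c\}$. Let $m$ be an integer, large in terms of $n,D,B,c$, and put
$$
\theta=m^{-1/4},\qquad L_j=K^{-j}.
$$
For a word $\omega\in V^m$ define
$$
u_\omega(t)=\theta^2\sum_{j=1}^mL_j^{k+1}\psi_{\omega_j}(t/L_j),\qquad \gamma_\omega=\mathsf ju_\omega:[0,1]\to J.
$$
We call the curves $\gamma_\omega$ \emph{wires}. Their speeds are not uniformly bounded, and the next lemma substitutes for such a bound.

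\begin{lemma}\label{lem:straight}
For every $\omega\in V^m$ and $t,t'\in[0,1]$,
$$
d(\gamma_\omega(t),\gamma_\omega(t'))\lesssim|t-t'|+|u_\omega^{(k)}(t)-u_\omega^{(k)}(t')|.
$$
\end{lemma}

\begin{proof}
Let $\tau=|t-t'|>0$. Write $u_\omega=u_1+u_2$, where $u_1$ consists of the terms with $L_j\ge\tau$. We may assume that $B\theta^2\le1$. Summing geometric series,
$$
|u_2^{(r)}|\le2\tau^{k+1-r}\quad(0\le r\le k),\qquad |u_1^{(k+2)}|\le2/\tau.
$$
By the first estimate and~\eqref{eq:box}, $d(\gamma_\omega(s),\mathsf ju_1(s))\lesssim\tau$ for all $s$. By the second, between $t$ and $t'$ the function $u_1^{(k+1)}$ stays within $2$ of its average. So the length of $\mathsf ju_1$ on this interval is at most
$$
3\tau+|u_1^{(k)}(t)-u_1^{(k)}(t')|\le7\tau+|u_\omega^{(k)}(t)-u_\omega^{(k)}(t')|.\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:sep}
Let $j$ be the first index at which $\omega,\omega'\in V^m$ differ, and put $a=\omega_j$, $b=\omega_j'$. Then for all $t,t'\in[0,1]$,
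\begin{equation}\label{eq:sep}
d(\gamma_\omega(t),\gamma_{\omega'}(t'))\gtrsim\theta L_j\rho(a,b).
\end{equation}
If $\omega,\omega'$ differ only at $j$, and $t=(i+s_{ab})L_j$ for an integer $0\le i<K^j$, then
\begin{equation}\label{eq:meet}
d(\gamma_\omega(t),\gamma_{\omega'}(t))\lesssim\theta L_j\rho(a,b).
\end{equation}
\end{lemma}

\begin{proof}
Let $v=u_\omega-u_{\omega'}$ and $\phi=\psi_a-\psi_b$. For $r\le k$ and all $s$, the choice of $K$ gives
$$
\bigl|v^{(r)}(s)-\theta^2L_j^{k+1-r}\phi^{(r)}(s/L_j)\bigr|\le\frac{2B}{K-1}\,\theta^2L_j^{k+1-r}\le\frac c4\,\theta^2L_j^{k+1-r}.
$$
By Lemma~\ref{lem:braid}(i), either $|v^{(k-1)}(t')|\ge\frac14(\theta L_j\rho(a,b))^2$, or else $k=2$ and
$$
|v(t')|\ge\tfrac34c\,\theta^2L_j^3\ge(\theta L_jD)^3,
$$
since $\theta$ is small. In both cases~\eqref{eq:box} yields
$$
d(\gamma_\omega(t'),\gamma_{\omega'}(t'))\gtrsim\theta L_j\rho(a,b).
$$

Now let $\delta=d(\gamma_\omega(t),\gamma_{\omega'}(t'))$. By~\eqref{eq:proj} we have $|t-t'|\le\delta$ and
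$$
|u_\omega^{(k)}(t)-u_\omega^{(k)}(t')|\le\delta+|v^{(k)}(t')|\le\delta+4B\theta^2L_j.
$$
Lemma~\ref{lem:straight} and the triangle inequality therefore give
$$
\theta L_j\rho(a,b)\lesssim d(\gamma_\omega(t'),\gamma_\omega(t))+\delta\lesssim\delta+B\theta^2L_j.
$$
As $\rho(a,b)\ge1$, the last term is absorbed once $B\theta$ is small. This proves~\eqref{eq:sep}.

If the words differ only at $j$, then $v(s)=\theta^2L_j^{k+1}\phi(s/L_j)$. By Lemma~\ref{lem:braid}(ii) and~\eqref{eq:box}, the distance in~\eqref{eq:meet} is $\lesssim B\theta^2L_j+\theta L_j\rho(a,b)\lesssim\theta L_j\rho(a,b)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:jet}}

Fix $o\in V$. The wires are disjoint by~\eqref{eq:sep}, so we can define a map from their union to $\F(V)$ by
$$
\Phi(\gamma_\omega(t))=\theta\sum_{j=1}^mL_j(\delta_{\omega_j}-\delta_o).
$$
It is constant on each wire. If $\omega,\omega'$ first differ at $j$, then its values on the two wires differ by at most
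$$
\theta L_j\Bigl(\rho(\omega_j,\omega_j')+\frac D{K-1}\Bigr)\le2\theta L_j\rho(\omega_j,\omega_j').
$$
So $\Lip(\Phi)\lesssim1$ by~\eqref{eq:sep}. Extend $\Phi$ to $J$ by Theorem~\ref{thm:LN}, and let $S:\F(J)\to\F(V)$ be the induced operator. Then $\|S\|\lesssim1$.

Let $\omega$ be uniformly distributed on $V^m$. For $\mu\in\F(V)$, let $\mu(a)$ be its mass at $a$, and define
$$
T\mu=\frac1{m\theta}\sum_{j=1}^m\sum_{i=0}^{K^j-1}\E_\omega\bigl[n\mu(\omega_j)\,\delta_{\gamma_\omega(iL_j)}\bigr].
$$
Since $\E_\omega\mu(\omega_j)=0$, this measure has total mass zero. By independence of the letters,
$$
\E_\omega\bigl[n\mu(\omega_j)\Phi(\gamma_\omega(t))\bigr]=\theta L_j\mu.
$$
As $K^jL_j=1$, we obtain $ST\mu=\mu$.

It remains to prove that $\|T\mu\|\lesssim\rho(a,b)$ when $\mu=\delta_a-\delta_b$. Let $g:J\to\R$ be $1$-Lipschitz and put $g_\omega=g\circ\gamma_\omega$. We move each mass along its wire to the next meeting time:
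$$
g_\omega(iL_j)=g_\omega\bigl((i+s_{ab})L_j\bigr)-\int_{iL_j}^{(i+s_{ab})L_j}g_\omega'(t)\,dt.
$$
This gives $m\theta\langle g,T\mu\rangle=\Sigma_1-\Sigma_2$, where
$$
\Sigma_1=\sum_{j,i}\E_\omega\bigl[n\mu(\omega_j)\,g_\omega((i+s_{ab})L_j)\bigr],\qquad
\Sigma_2=\int_0^1\E_\omega\bigl[g_\omega'(t)\,\xi_\omega(t)\bigr]dt,
$$
and, with $\{\cdot\}$ denoting the fractional part,
$$
\xi_\omega(t)=\sum_{j=1}^mn\mu(\omega_j)\mathbf 1_{\{K^jt\}<s_{ab}}.
$$

The $(j,i)$ term of $\Sigma_1$ is an average of differences between the values of $g$ on two wires. Their words differ only at $j$, and the values are taken at a meeting time. By~\eqref{eq:meet} the term is $\lesssim\theta L_j\rho(a,b)$ in absolute value. Hence $|\Sigma_1|\lesssim m\theta\rho(a,b)$.

For fixed $t$, both $\xi_\omega(t)$ and $u_\omega^{(k+1)}(t)=\theta^2\sum_j\psi_{\omega_j}^{(k+1)}(t/L_j)$ are sums of independent terms of mean zero. Thus, for almost every $t$,
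$$
\E_\omega\xi_\omega(t)^2\le2nm,\qquad
\E_\omega g_\omega'(t)^2\le1+\E_\omega|u_\omega^{(k+1)}(t)|^2\le1+m\theta^4B^2.
$$
By the Cauchy--Schwarz inequality and the choice $\theta=m^{-1/4}$,
\begin{equation}\label{eq:error}
\frac{|\Sigma_2|}{m\theta}\le\frac{\sqrt{2nm(1+m\theta^4B^2)}}{m\theta}=\frac{\sqrt{2n(1+B^2)}}{m^{1/4}}.
\end{equation}
For large $m$ this is at most $1\le\rho(a,b)$. \qed

\section{Nilpotent groups}

\subsection{Lifting through central extensions}
The second averaging step shows that the choice of lifts to a central extension becomes irrelevant after smoothing along the center.

\begin{lemma}\label{lem:lift}
Let $G$ be a Carnot group, and let $Z=\exp\mathfrak z$, where $\mathfrak z$ is a central subspace of $\mathfrak g_r$ and $r\ge2$. If $G/Z$ has property {\rm(U)}, then so does $G$.
\end{lemma}

\begin{proof}
The quotient map $\pi$ is $1$-Lipschitz, and horizontal curves lift with the same length. Let $A\subseteq G/Z$ be finite, and choose $g_a\in\pi^{-1}(a)$ for $a\in A$. For $a,b\in A$ there is $z_{ab}\in Z$ with $d(g_a,g_bz_{ab})=d(a,b)$.

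Identify $Z$ with $\R^{\dim Z}$, and let $\lambda_R$ be normalized Lebesgue measure on $[0,R]^{\dim Z}$. Let $\nu_a$ be its image under $z\mapsto g_az$. Since $Z$ is central, $d(g_az,g_bz_{ab}z)=d(a,b)$ for all $z\in Z$. So for every $1$-Lipschitz $f:G\to\R$,
$$
\langle f,\nu_a-\nu_b\rangle\le d(a,b)+\int\bigl[f(g_bz_{ab}z)-f(g_bz)\bigr]d\lambda_R(z).
$$
The last integral pairs $f$ with a measure of total mass zero and total variation $O(1/R)$. Its support has diameter $O(R^{1/r})$. Hence the integral tends to $0$ as $R\to\infty$, uniformly in $f$.

For large $R$, the operator $U:\F(A)\to\F(G)$ given by $U(\delta_a-\delta_b)=\nu_a-\nu_b$ therefore has norm at most $2$. Moreover $\pi_*U$ is the inclusion of $\F(A)$ into $\F(G/Z)$. If $T:E\to\F(A)$ and $S$ witness (U) for $G/Z$, then $UT$ and $S\pi_*$ witness it for $G$.
\end{proof}

The top nonzero layer of a graded ideal is central. By induction, Lemma~\ref{lem:lift} therefore applies to the quotient by any graded ideal contained in $[\mathfrak g,\mathfrak g]$.

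\subsection{Proof of Theorem~\ref{thm:main}}
Let $G$ be a Carnot group with $\dim[\mathfrak g,\mathfrak g]\ge2$. We will find a subalgebra $\mathfrak h$ generated by a subspace of $\mathfrak g_1$, and a graded ideal of $\mathfrak h$ inside $[\mathfrak h,\mathfrak h]$, such that the quotient is~\eqref{eq:alg1} or~\eqref{eq:alg2}. Then $G$ has property (U) by Section~\ref{sec:jet}, Lemma~\ref{lem:lift} and Lemma~\ref{lem:local}.

Suppose first that $\mathfrak g_3\ne0$. There are $X,Y\in\mathfrak g_1$ with $[X,[X,Y]]\ne0$. Otherwise the trilinear map $[P,[Q,R]]$ on $\mathfrak g_1$ would be totally antisymmetric, and the Jacobi identity would force it to vanish.

Let $\mathfrak h$ be generated by $X,Y$, and put $Z=[X,Y]$ and $W=[X,Z]$. Divide by the layers of degree at least $4$ and by a complement of $\R W$ in the third layer. In the quotient, $[Y,Z]=\alpha W$ for some $\alpha$. Replacing $Y$ by $Y-\alpha X$ gives~\eqref{eq:alg2}.

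Suppose next that $\mathfrak g_3=0$, so that $\dim\mathfrak g_2\ge2$. We claim that some $X\in\mathfrak g_1$ has $\dim[X,\mathfrak g_1]\ge2$. Choose $P,Q,P',Q'\in\mathfrak g_1$ with $[P,Q]$ and $[P',Q']$ independent. If the claim fails, then $[P,Q']$ and $[P',Q]$ lie in both of the lines spanned by these two brackets, so they vanish. But then $X=P+P'$ satisfies the claim.

Pick $Y_1,Y_2\in\mathfrak g_1$ such that the vectors $Z_i=[X,Y_i]$ are independent, and let $\mathfrak h$ be generated by $X,Y_1,Y_2$. Divide by a complement of $\mathrm{span}(Z_1,Z_2)$ in its second layer. In the quotient, $[Y_1,Y_2]=\alpha_1Z_1+\alpha_2Z_2$. Replacing $Y_1$ by $Y_1-\alpha_2X$ and $Y_2$ by $Y_2+\alpha_1X$ gives~\eqref{eq:alg1}.

Finally, let $\Gamma$ be a finitely generated nilpotent group. By Pansu's theorem~\cite{Pan}, its rescaled word metrics converge in the pointed Gromov--Hausdorff sense to a Carnot group $G$. The dimension of $[G,G]$ is the Hirsch length of $[\Gamma,\Gamma]$. Every finite subset of $G$ thus embeds into $\Gamma$ with distortion at most $2$, and Lemma~\ref{lem:local} applies. \qed

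\subsection{Wasserstein spaces and Lipschitz functions}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:W}}]
Balls in a Carnot group inherit property (U), by dilation and Lemma~\ref{lem:local}. So $\F(M)$ has no finite cotype. By the Maurey--Pisier theorem~\cite{MP} it contains every $\ell_\infty^N$ almost isometrically. Hence any finite metric space $V$ has an embedding $a\mapsto\mu_a$ into $\F(M)$ with distortion $1+\eta$, and we may take the $\mu_a$ finitely supported.

Choose a nonzero finitely supported positive measure $\nu$ with $\nu+\mu_a\ge0$ for all $a$. By Kantorovich duality, the probability measures $(\nu+\mu_a)/\nu(M)$ have pairwise Wasserstein distances $\|\mu_a-\mu_b\|/\nu(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:Lip}}]
Let $(E_i)$ be a sequence of finite dimensional normed spaces that is dense in every Banach--Mazur compactum, with each term repeated infinitely often. Put $C_1=(\sum_iE_i)_{\ell_1}$. Johnson~\cite{Joh} proved that the dual of every separable Banach space is isomorphic to a complemented subspace of $C_1^*$.

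By property (U) there are finite sets $A_i\subseteq M$, operators $T_i:E_i\to\F(A_i)$ of norm at most $1$, and $C$-Lipschitz maps $\Phi_i:A_i\to E_i$ that induce left inverses of the $T_i$. We may assume that $\Phi_i$ vanishes at some point of $A_i$. After translating, we may also assume that
$$
d(A_i,A_j)\ge\diam(A_i)+\diam(A_j)\qquad(i\ne j).
$$
The $\Phi_i$ then combine into a $C$-Lipschitz map $\bigcup_iA_i\to C_1$, which extends to $M$ by Theorem~\ref{thm:LN}. The induced operator is a left inverse of $\sum_iT_i:C_1\to\F(M)$. So $C_1$ is complemented in $\F(M)$.

Thus each of $C_1^*$ and $\Lip_0(M)$ is isomorphic to a complemented subspace of the other. Since $C_1^*$ is isomorphic to $\ell_\infty(C_1^*)$, the Pe\l czy\'nski decomposition method shows that they are isomorphic. The same argument applies to $c_0$, which contains a bi-Lipschitz copy of the doubling set $\bigcup_iA_i$ by Aharoni's theorem~\cite{Aha}.

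Finally, there is a separable Banach space without the approximation property~\cite{Enf}. Its dual also fails this property, and is complemented in $\Lip_0(M)$.
\end{proof}

\section{Random regular graphs}

In this section the implicit constants may depend on the degree $\Delta$. Graphs carry their shortest-path metric, and $e(S)$ is the number of edges spanned by a vertex set $S$. The first lemma is standard, and we include the calculation.

\begin{lemma}\label{lem:random}
There is $A=A(\Delta)\ge1$ such that, with probability tending to $1$, a random $\Delta$-regular graph $G=(V,E)$ on $n$ vertices has the following properties.
\begin{enumerate}
\item[(a)] For every $N$ and every $1$-Lipschitz map $F:V\to\R^N$ of mean zero, the set $\{|F|\ge r\}$ has at most $Ane^{-r/A}$ elements for all $r\ge0$.
\item[(b)] Every nonempty proper subset $S\subset V$ satisfies
$$
e(S)\le\Bigl(1+\frac A{\log(n/|S|)}\Bigr)|S|.
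$$
\end{enumerate}
\end{lemma}

\begin{proof}
With probability tending to $1$, the expansion of $G$ is bounded below~\cite{Bol}. By Cheeger's inequality, so is its spectral gap. Applying the gap to each coordinate gives $\frac1n\sum_x|F(x)|^2\lesssim1$. So $|F|\le r_0$ on at least half of the vertices, where $r_0\lesssim1$. For $r>r_0+1$, the $(r-r_0-1)$-neighborhood of $\{|F|\ge r\}$ misses these vertices. Expansion now gives (a).

For (b) we may work in the pairing model, in which the graph is simple with probability bounded below. Let $s=|S|$ and $h=\log(n/s)$. If $h<2+2\log\Delta$, the inequality is trivial once $A\ge\Delta(1+\log\Delta)$. Otherwise, let $t$ be the least integer exceeding $s(1+A/h)$. We may assume that $2t\le\Delta s$. A given set of size $s$ spans at least $t$ edges with probability at most
$$
\frac{(\Delta s)^{2t}}{2^tt!}\Bigl(\frac2{\Delta n}\Bigr)^t\le\Bigl(\frac{e\Delta s}n\Bigr)^t.
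$$
Multiply by $\binom ns\le(en/s)^s$, and use $t-s\ge\frac12(1+As/h)$. The probability that some set of size $s$ violates (b) is at most
$$
\exp\Bigl(s(2+\log\Delta)-\frac{(t-s)h}2\Bigr)\le\Bigl(\frac sn\Bigr)^{1/4}e^{-s},
$$
provided that $A\ge12+4\log\Delta$. The sum over $s$ is $O(n^{-1/4})$.
\end{proof}

We will represent each Lipschitz map into $\R^N$ by the Rademacher coefficients of a random Lipschitz function. Let $\e$ be uniform on $\{-1,1\}^N$. Khintchine's inequality and the Hahn--Banach theorem provide, for every $v\in\R^N$, numbers $s_\e(v)$ with
$$
|s_\e(v)|\le\sqrt2\,|v|,\qquad\E_\e[\e\,s_\e(v)]=v.
$$

\begin{lemma}\label{lem:sparse}
Let $H$ be a finite graph, and let $h\ge0$ be an integer such that $h\,e(S)\le(h+1)|S|$ for every vertex set $S$. Let $F:V(H)\to\R^N$ satisfy $|F|\le R$, and $|F(x)-F(y)|\le1$ on edges. Then there are functions $f_\e:V(H)\to\R$ with $\E_\e[\e f_\e]=F$ and
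$$
|f_\e|\le\sqrt2\,(h+1+2R),\qquad |f_\e(x)-f_\e(y)|\le\sqrt2\Bigl(4+\frac{7R}{h+1}\Bigr)\ \text{ on edges}.
$$
\end{lemma}

\begin{proof}
By Hall's theorem, we can take $h$ copies of each edge and assign each copy to one of its endpoints so that no vertex receives more than $h+1$ copies. By K\H onig's edge coloring theorem, the resulting bipartite multigraph between edges and vertices splits into $h+1$ matchings. Every edge of $H$ is covered by exactly $h$ of them.

Choose one of these matchings uniformly at random, and put $\sigma x=y$ when the edge $xy$ is matched to $x$. Then $\sigma$ is a partially defined map. Each edge has the form $\{x,\sigma x\}$ with probability $\alpha=h/(h+1)$.

If $\sigma x$ is defined, put $w(x)=F(x)-\alpha F(\sigma x)$, so that $|w(x)|\le1+R/(h+1)$. Otherwise put $w(x)=F(x)$. Let
$$
f_\e^\sigma(x)=\sum_{i\ge0}\alpha^is_\e\bigl(w(\sigma^ix)\bigr),
$$
where the sum runs over those $i$ for which $\sigma^ix$ is defined. Telescoping gives $\E_\e[\e f_\e^\sigma]=F$. At most one term of the sum comes from a vertex at which $\sigma$ is undefined. Hence
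$$
|f_\e^\sigma|\le Q:=\sqrt2\,(h+1+2R).
$$

If $y=\sigma x$, then $f_\e^\sigma(x)=s_\e(w(x))+\alpha f_\e^\sigma(y)$, and so
$$
|f_\e^\sigma(x)-f_\e^\sigma(y)|\le\sqrt2\Bigl(1+\frac R{h+1}\Bigr)+\frac Q{h+1}.
$$
A given edge is unused with probability $1/(h+1)$, and in that case the increment along it is at most $2Q$. The average $f_\e=\E_\sigma f_\e^\sigma$ therefore has the required properties.
\end{proof}

The lemma gives a bounded Lipschitz constant when the amplitude $R$ is comparable to the sparsity $h$. Properties (a) and (b) say that this is the case at every level of $|F|$.

\begin{prop}\label{prop:rep}
Let $G$ satisfy {\rm(a)} and {\rm(b)}, and let $F:V\to\R^N$ be $1$-Lipschitz with mean zero. Then there are $f_\e:V\to\R$ with $\Lip(f_\e)\lesssim1$ and $\E_\e[\e f_\e]=F$.
\end{prop}

\begin{proof}
For $j\ge0$, let $\chi_j:[0,\infty)\to[0,1]$ be constant on $[0,1]$ and affine on each interval $[2^i,2^{i+1}]$, with $\chi_j(2^i)=\delta_{ij}$ for $i\ge0$. These functions sum to $1$. The map $F_j=\chi_j(|F|)F$ is $5$-Lipschitz and bounded by $2^{j+1}$.

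Put $\widetilde\chi_j=\chi_{j-1}+\chi_j+\chi_{j+1}$, where $\chi_{-1}=0$. This function equals $1$ on the support of $\chi_j$ and has Lipschitz constant at most $2^{2-j}$. Every edge that meets the support of $\widetilde\chi_j(|F|)$ lies inside
$$
S_j=\{x\in V:\ |F(x)|\ge2^{j-2}-1\}.
$$
For nonempty $S_j$, let
$$
h_j=\min\Bigl\{2^j,\ \Bigl\lfloor\frac1A\log\frac n{|S_j|}\Bigr\rfloor\Bigr\}.
$$
By (a), $h_j+1\asymp2^j$. By (b), the graph induced on $S_j$ satisfies the hypothesis of Lemma~\ref{lem:sparse} with $h=h_j$. Apply that lemma to $F_j/5$ and multiply the result by $5$. We get functions $f_{j,\e}$ on $S_j$ with $\E_\e[\e f_{j,\e}]=F_j$, with $|f_{j,\e}|\lesssim2^j$, and with increments $\lesssim1$ on the edges inside $S_j$.

Each product $\widetilde\chi_j(|F|)f_{j,\e}$, extended by zero, has increments $\lesssim1$ on all edges of $G$. At each vertex at most four of these products are nonzero. So $f_\e=\sum_j\widetilde\chi_j(|F|)f_{j,\e}$ has $\Lip(f_\e)\lesssim1$, and
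$$
\E_\e[\e f_\e]=\sum_j\widetilde\chi_j(|F|)F_j=F.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorems~{\rm\ref{thm:exp}} and~{\rm\ref{thm:dist}}]
Let $G$ satisfy (a) and (b), and let $\mu_1,\dots,\mu_N\in\F(G)$. Choose $1$-Lipschitz functions $g_i$ of mean zero with $\langle g_i,\mu_i\rangle=\|\mu_i\|$. Choose a unit vector $(a_i)\in\R^N$ with $\sum_ia_i\|\mu_i\|=(\sum_i\|\mu_i\|^2)^{1/2}$. The map $F=(a_ig_i)_{i\le N}$ is $1$-Lipschitz, so Proposition~\ref{prop:rep} gives
$$
\Bigl(\sum_i\|\mu_i\|^2\Bigr)^{1/2}=\sum_i\langle a_ig_i,\mu_i\rangle=\E_\e\Bigl\langle f_\e,\sum_i\e_i\mu_i\Bigr\rangle\lesssim\E_\e\Bigl\|\sum_i\e_i\mu_i\Bigr\|.
$$
This proves Theorem~\ref{thm:exp}.

For each large even $n$, choose a $3$-regular expander $G_n$ on $n$ vertices that satisfies (a) and (b). The space $X=(\sum_n\F(G_n))_{\ell_2}$ has cotype $2$ and contains each $G_n$ isometrically. The Euclidean distortion of $G_n$ is at least a constant multiple of $\log n$~\cite{LLR}. With Bourgain's upper bound, this proves Theorem~\ref{thm:dist}.
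\end{proof}

\section{Discussion and open problems}

1. Does $\F(\R^3)$ have finite cotype? One can braid wires in $\R^3$, but separating them by $\theta L_j$ then changes their slopes by order $\theta$, rather than $\theta^2$. The term $m\theta^4$ in~\eqref{eq:error} becomes $m\theta^2$. The resulting bound is never smaller than $B\sqrt{2n}$, which depends on $V$.

\smallskip
2. Does the Heisenberg group have property (U)? Its center is one dimensional. Two wires can change order in the central direction only by separating horizontally, and this brings back the Euclidean cost.

\smallskip
3. The space in Theorem~\ref{thm:dist} contains $\ell_1$. Can a sequence of expanders embed with bounded distortion into a Banach space of nontrivial type?

\end{document}
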